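\documentclass[reqno,12pt]{amsart}
\usepackage{amssymb}
\usepackage{a4}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\numberwithin{equation}{section}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\p}{\partial}
\newcommand{\eps}{\varepsilon}
\newcommand{\D}{\mathcal{D}}
\newcommand{\supp}{\operatorname{supp}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\dv}{\operatorname{div}}
\newcommand{\jx}{\langle x\rangle}

\begin{document}

\title[Transmission eigenvalues in domains with corners]
{The interior transmission problem in domains with corners and optimal
bounds on transmission eigenvalues}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We consider the interior transmission problem in a bounded domain of any
dimension which may have edges, polyhedral vertices and conical points. The
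index of refraction is Lipschitz near the boundary and differs from $1$
there. We prove that every transmission eigenvalue $\lambda$ lies within
distance $C|\lambda|^{1/2}$ of the positive real axis. The exponent is optimal.
\end{abstract}

\maketitle

\section{Introduction and statement of results}

Transmission eigenvalues arise in inverse scattering by an inhomogeneous
medium, as the exceptional frequencies of the sampling methods and as data
carrying information on the medium, see \cite{CCH}. Their discreteness goes
back to \cite{CKP}, and the existence of real ones to \cite{PS,CGH}. The
problem is not selfadjoint, and non-real eigenvalues do occur \cite{LC}.

Hitrik, Krupchyk, Ola and P\"aiv\"arinta \cite{HKOP} proved that for a smooth
domain and a smooth positive contrast, the large transmission eigenvalues
satisfy
\begin{equation}\label{parab}
\Re\lambda>0,\qquad |\Im\lambda|\le C|\lambda|^{1-\delta},
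\end{equation}
with $\delta=1/25$. For smooth data, Vodev obtained every $\delta<1/4$ in
\cite{V1}, and the optimal value $\delta=1/2$ in \cite{V2}, after the ball
had been treated in \cite{PV}. For indices which are Lipschitz near the
boundary and at least $C^{1,1}$ along it, he obtained \eqref{parab} with some
$\delta\le1/5$ in \cite{V3}. All these works assume that the boundary is
$C^\infty$. Their methods do not apply at a corner, where the eigenfunctions
may even be unbounded \cite{BP}.

The purpose of this paper is to prove \eqref{parab} with $\delta=1/2$ for
domains with corners and for Lipschitz indices.

Let us describe the setting. A \emph{polyhedral cone} is the interior,
assumed non-empty, of a finite union of closed convex polyhedral cones with
vertex $0$. A \emph{smooth cone} is an open cone over a proper, smoothly
bounded, open subset of the unit sphere. We say that a bounded open set
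$\Omega\subset\R^n$ is a \emph{domain with corners} if each $x_0\in\p\Omega$
has a neighborhood in which a $C^{1,1}$ diffeomorphism, taking $x_0$ to $0$,
identifies $\Omega$ with a polyhedral or a smooth cone. Examples are all
polytopes, convex or not, curvilinear polygons without cusps, $C^{1,1}$
domains, half-balls, and finite circular cylinders and cones.

Let $m\in L^\infty(\Omega,\R)$. A number $0\neq\lambda\in\C$ is a
transmission eigenvalue if there are $v,w\in L^2(\Omega)$, not both zero,
such that
\begin{equation}\label{ITP}
(\Delta+\lambda)v=0,\quad (\Delta+\lambda(1+m))w=0\quad\text{in }\Omega,
\qquad w-v\in H^2_0(\Omega).
\end{equation}
Here $H^2_0(\Omega)$ is the closure of $C_0^\infty(\Omega)$ in $H^2(\R^n)$.
Our main result is as follows.

\begin{thm}\label{main}
Let $\Omega\subset\R^n$ be a domain with corners. Assume that
$\operatorname{ess\,inf}(1+m)>0$, and that near $\p\Omega$ the function $m$
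agrees with a Lipschitz function on $\R^n$ which has no zeros on $\p\Omega$.
Then there is $C>0$ such that all transmission eigenvalues satisfy
\[
\dist(\lambda,[0,\infty))\le C|\lambda|^{1/2}.
\]
In particular, \eqref{parab} holds with $\delta=1/2$ when $|\lambda|>C^2$.
\end{thm}

\textbf{Remark}. Equivalently, the wave numbers $k=\sqrt\lambda$ lie in a
horizontal strip. The exponent $1/2$ cannot be lowered, as is known from
\cite{LC}. For instance, in the unit ball of $\R^3$ with $m=5/4$, the problem
\eqref{ITP} has a radial solution when
\[
\tfrac32\sin k\cos\tfrac{3k}2-\cos k\sin\tfrac{3k}2
=\sin^3\tfrac k2\,\big(4\sin^2\tfrac k2-5\big)=0,
\]
and thus for $k=(2j+1)\pi+2i\log\frac{1+\sqrt5}2$, $j\in\mathbb Z$.

The proof has several steps and uses no parametrix. In Sections \ref{s2} and
\ref{s3} we reduce the theorem to an estimate in a cone for the fourth order
operator of \cite{RS,PS}. Section \ref{s4} treats constant coefficients. In
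Section \ref{s5} we distort the cone into the complex domain, along the
gradient of a convex function. This creates damping transversally to each
face, edge and vertex, and allows us to invert the distorted problem. The
distortion moves points by a bounded number of wavelengths, and we show in
Section \ref{s6} that undoing it costs only a constant factor. Sections
\ref{s4}--\ref{s6} concern polyhedral cones, and the changes for smooth cones
are given in Section \ref{s7}. The convex function is constructed in the
appendix.

The method of complex distortion is due to Aguilar and Combes \cite{AC} and
Hunziker \cite{Hu}. Convex functions adapted to a family of subspaces come
from the work of Graf \cite{Gr} and Yafaev \cite{Ya} on the $N$-body problem.
The positivity that we require of ours is of Morawetz type \cite{Mo}.

Our argument uses the conical structure of the boundary. It does not cover
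general Lipschitz or convex domains, nor pyramids whose tangent cone has both
edges and curved faces. It would be interesting to know whether the theorem
holds for all convex domains.

\section{A fourth order boundary value problem in a cone}\label{s2}

We write $\|\cdot\|$ for the $L^2$ norm and $\|\cdot\|_E$ for the norm in
$L^2(E)$. Functions on a cone $\Gamma$ are extended by zero. The space
$H^{-2}(\Gamma)$ is the dual of $H^2_0(\Gamma)$, and the pairing
$\langle\cdot,\cdot\rangle$ is bilinear. Symmetry of operators refers to this
pairing. We say that $u$ is locally in $H_0^2(\Gamma)$ if
$\chi u\in H^2_0(\Gamma)$ for all $\chi\in C_0^\infty(\R^n)$.

Given a second order operator $P$, a function $m$ and $z\in\C$, define
$T[P]:H^2_0(\Gamma)\to H^{-2}(\Gamma)$ by
\begin{equation}\label{form}
\langle T[P]u,\varphi\rangle
=\int_\Gamma\frac1m\,(P+z(1+m))u\;(P+z)\varphi\,dx .
\end{equation}
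The integral equals
$\int m^{-1}(P+z)u\,(P+z)\varphi+z\int u\,(P+z)\varphi$, so $T[P]$ is
symmetric if $P$ is. A symmetric operator $H^2_0\to H^{-2}$ which is bounded
from below is invertible. Unless otherwise indicated, operator norms are
taken between these two spaces.

All the forms below have bounded coefficients, and their principal part is
close to $c\int\Delta u\,\Delta\varphi$ for a constant $c\ne0$. Let $T$ be
the operator of such a form. Since $\|\nabla^2u\|=\|\Delta u\|$ on $H^2_0$,
G\aa rding's inequality holds, whatever the boundary. Testing with
$\chi^4\bar u$, where $\chi$ is a cutoff, gives the usual local estimate
\begin{equation}\label{loc}
\|u\|_{H^2(E)}\le C\big(\|u\|_{E^+}+\|Tu\|_{H^{-2}(\Gamma\cap E^+)}\big),
\quad E^+=\{x:\dist(x,E)<1\}.
\end{equation}
Here $C$ is independent of $E$, and for bounded $E$ it suffices that $u$ be
locally in $H^2_0(\Gamma)$. Moreover,
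\begin{equation}\label{up}
\begin{gathered}
\text{if }\|u\|\le M\|Tu\|\text{ for all }u\in H^2_0\text{ with }Tu\in L^2,\\
\text{then }\|u\|_{H^2}\le C(1+M)\|Tu\|_{H^{-2}}\text{ for all }u\in H_0^2 .
\end{gathered}
\end{equation}
Indeed, $T+c\Lambda$ is invertible for large $\Lambda$. With
$u_0=(T+c\Lambda)^{-1}Tu$ we have $T(u-u_0)=c\Lambda u_0$, and we apply the
hypothesis and \eqref{loc} to $u-u_0$.

The following estimate is the core of the paper.

\begin{prop}\label{cone}
Let $\Gamma\ne\R^n$ be a polyhedral or a smooth cone, and let $m_0>-1$,
$m_0\neq0$. There are $\delta_0,C_0>0$ with the following property. Let $A$
be a real symmetric matrix function and $m$ a real function on $\R^n$, both
Lipschitz with constant $\kappa>0$, such that $|A-I|+|m-m_0|\le\delta_0$. If
\[
|z|=1,\qquad \Im z\ge0,\qquad \eps:=\dist(z,[0,\infty))\ge C_0\kappa,
\]
then $T=T[\dv A\nabla]$ is invertible and $\|T^{-1}\|\le C_0/\eps$.
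\end{prop}

\section{Semiclassical reduction}\label{s3}

We show that Proposition \ref{cone} implies Theorem \ref{main}. Let $v,w$
solve \eqref{ITP}, with $\|v\|+\|w\|=1$. We may assume that $|\lambda|\ge1$
and, by conjugation, that $\Im\lambda\ge0$. Write $\lambda=z/h^2$ with
$|z|=1$, and let $\eps=\dist(z,[0,\infty))$. We must bound $\eps/h$, so we
may suppose that this ratio is large. The function $u=w-v$ satisfies
\[
(h^2\Delta+z(1+m))u=-zmv,
\]
and therefore $\|u\|+\|h\nabla u\|\le C$.

Let $x_0\in\p\Omega$, and let $\Psi$ be a $C^{1,1}$ diffeomorphism taking a
cone $\Gamma$ near $0$ to $\Omega$ near $x_0$. Replacing $\Gamma$ by a linear
image, we arrange that $D\Psi(0)=I$. In the coordinates $x\mapsto\Psi(hx)$,
$|x|\le r/h$, the operator $h^2\Delta$ becomes $P+O_{L^\infty}(h)\cdot\nabla$,
where
\[
P=\dv A\nabla,\qquad A(x)=(D\Psi^{t}D\Psi)^{-1}(hx).
\]
Let $\mathcal J(x)=|\det D\Psi(hx)|$. Extend $A$, $\mathcal J$ and the
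transformed $m$ to $\R^n$ by composing with the nearest point projection onto
the ball $|x|\le r/h$. For a small fixed $r$, Proposition \ref{cone} applies,
with $m_0=m(x_0)$ and $\kappa=Ch$.

Take $\chi\in C_0^\infty(\Psi(B(0,r)))$, equal to $1$ near $x_0$. Put
$\tilde u(x)=h^{n/2}(\chi u)(\Psi(hx))$, and define $\tilde v$ in the same
way. Then $\tilde u\in H^2_0(\Gamma)$, and the equations for $u$ and $v$ give
\begin{gather*}
(P+z(1+m))\tilde u=-zm\tilde v+O_{L^2}(h),\\
\int\tilde v\,(P+z)\varphi\;\mathcal J\,dx=O(h)\|\varphi\|_{H^2},
\qquad\varphi\in H_0^2(\Gamma).
\end{gather*}
A mollification $\mathcal J_*$ of $\mathcal J$ at unit scale satisfies
$|\mathcal J-\mathcal J_*|+|\nabla\mathcal J_*|+|\nabla^2\mathcal J_*|\le Ch$.
Replacing $\varphi$ by $\varphi/\mathcal J_*$, we may therefore drop
$\mathcal J$. It follows that $\|T\tilde u\|_{H^{-2}}\le Ch$, and hence
$\|\tilde u\|_{H^2}+\|\tilde v\|\le Ch/\eps$. Thus $v$ and $w$ are
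$O(h/\eps)$ in $L^2$ of a fixed neighborhood of $\p\Omega$.

Next let $\chi\in C_0^\infty(\Omega)$ and $f=\chi w$. By Caccioppoli's
inequality, $(h^2\Delta+z(1+m))f=O_{L^2}(h)$. Pairing with $\bar f$, we get
\[
\eps\int(1+m)|f|^2\le\Big|z\int(1+m)|f|^2-\|h\nabla f\|^2\Big|\le Ch\|f\|.
\]
Hence $\|\chi w\|\le Ch/\eps$, and likewise for $v$. Altogether
$1\le Ch/\eps$, which proves Theorem \ref{main}.

\section{The problem with constant coefficients}\label{s4}

Let $\Gamma\subset\R^k$ be a polyhedral cone. For $p\in\overline\Gamma$, let
$\Gamma_p$ be the cone which agrees with $\Gamma-p$ near $0$, and set
\[
Y_p=\{y:\Gamma_p+\R y=\Gamma_p\}.
\]
There are finitely many cones $\Gamma_p$, and all are polyhedral. The
subspace $Y_p$ contains $p$, and $\Gamma=\Gamma_p$ in a conic neighborhood of
$p$. If $p\in\p\Gamma$, then $\Gamma_p\ne\R^k$.

We write $T_a=(\Delta+a_1)(\Delta+a_2)$ for $a=(a_1,a_2)\in\C^2$.

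\begin{prop}\label{model}
If $a_1,a_2\notin[0,\infty)$, then $T_a:H^2_0(\Gamma)\to H^{-2}(\Gamma)$ is
invertible.
\end{prop}

\begin{proof}
We use induction on $k$, the case $k=0$ being trivial. If
$\Gamma=\R\times\Gamma'$, the Fourier transform in the first variable gives
the operators $T_{(a_1-\zeta^2,a_2-\zeta^2)}$ on $\Gamma'$. They are
invertible, locally uniformly in $\zeta\in\R$. For large $\zeta$, the real
part of their symbol is at least $(\zeta^2+|\xi'|^2)^2/2$. The claim follows
in this case.

In general, take a partition of unity $\psi_0,\dots,\psi_N$ on
$\overline\Gamma$ with $\psi_0\in C_0^\infty$, such that for $j\ge1$ the
function $\psi_j$ is homogeneous of degree $0$ at infinity and
$\Gamma=\Gamma_{e_j}$ near its support, for some $e_j\ne0$. We apply the
previous case to $\psi_ju$, $j\geq1$, and \eqref{loc} to $\psi_0u$. This gives
\begin{equation}\label{fred}
\|u\|_{H^2}\le C\|T_au\|_{H^{-2}}+C\|\jx^{-1}u\|_{H^1}.
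\end{equation}
The last term is compact and $T_a$ is symmetric, so $T_a$ is Fredholm of
index zero.

Let $\alpha_j=\arg(-a_j)\in(-\pi,\pi)$. Then $t\mapsto T_{ta}$ is a
holomorphic Fredholm family in the sector $|\alpha_j+\arg t|<\pi$, $j=1,2$.
This sector contains $1$ and $t_0=e^{-i(\alpha_1+\alpha_2)/2}$. The symbol of
$T_{t_0a}$ is
\[
(|\xi|^2+|a_1|e^{i\gamma})(|\xi|^2+|a_2|e^{-i\gamma}),\qquad
\gamma=(\alpha_1-\alpha_2)/2\in(-\pi,\pi).
\]
If, say, $|a_1|\ge|a_2|$, its argument lies between $0$ and $\gamma$. Hence
$e^{-i\gamma/2}T_{t_0a}$ is coercive. By the analytic Fredholm theorem, the
set of $t$ for which $T_{ta}$ has a kernel is discrete. By dilation of
$\Gamma$, this set is a union of rays. It is therefore empty.
\end{proof}

If $\Gamma\ne\R^k$, its complement contains an open cone. Poincar\'e's
inequality on spheres, or Hardy's inequality when $k=1$, then gives
\begin{equation}\label{hardy}
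\big\||x|^{-1}u\big\|_{|x|<R}\le C\|\nabla u\|_{|x|<R},\qquad R>0,
\end{equation}
for $u$ locally in $H^2_0(\Gamma)$. In the next result one of the $a_j$ may
vanish. This will correspond to waves which travel along an edge or a face.

\begin{prop}\label{liou}
Let $\Gamma\ne\R^k$, $a_1,a_2\notin(0,\infty)$ and $a\ne0$. If $u$ is locally
in $H^2_0(\Gamma)$, $\nabla u\in L^2$, and $T_au=0$ in $\Gamma$, then $u=0$.
\end{prop}

\begin{proof}
Suppose first that $a_1a_2\ne0$. Let $\omega=\langle sx\rangle^{-1}$, $s>0$.
By \eqref{hardy}, and by \eqref{loc} on dyadic annuli,
$\omega u\in H^2_0(\Gamma)$. The operator $\omega T_a\omega^{-1}=T_a+O(s)$
annihilates $\omega u$ and is invertible for small $s$. Hence $u=0$.

Now let $a_1=0$. Take $\chi\in C_0^\infty(B(0,2))$ equal to $1$ on $B(0,1)$,
and put $\chi_R=\chi(\cdot/R)$ and $E_R=\{R/2<|x|<3R\}$. By \eqref{loc},
$\|\Delta u\|_{R<|x|<2R}\le C\|u\|_{E_R}$. Commuting one factor $\chi_R$ in
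the identity $\langle T_au,\chi_R^2\bar u\rangle=0$, we find
\[
\big|\|\Delta(\chi_Ru)\|^2-a_2\|\nabla(\chi_Ru)\|^2\big|
\le C\big(\|\nabla u\|_{E_R}^2+R^{-2}\|u\|_{E_R}^2\big).
\]
The right hand side tends to $0$ as $R\to\infty$, by \eqref{hardy}. Since
$a_2\notin[0,\infty)$, we get $\nabla u=0$, and so $u=0$.
\end{proof}

\section{Inverting the distorted problem}\label{s5}

\subsection{The distortion}
Let $\Gamma\ne\R^n$ be a polyhedral cone. The following result is proved in
the appendix.

\begin{prop}\label{weight}
There are $\phi\in C^\infty(\R^n,\R)$, $b\in C^1(\Gamma,\R^n)$, a bounded
function $\mu>0$ on $\Gamma$, and $c,C>0$, such that the following holds.
\begin{itemize}
\item[(a)] All derivatives of $\phi$ of positive order are bounded, and so is
$x\cdot\nabla\phi-\phi$.
\item[(b)] If $p\in\p\Gamma$, then $\nabla\phi(p)\in Y_p$, and there is
$\tau(p)\ge c$ with $\phi''(p)\nu=\tau(p)\nu$ for all $\nu\perp Y_p$.
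\item[(c)] In $\Gamma$, $|b|\le C\mu^2$ and $|\nabla^j\phi|\le C\mu^{j-1}$ for
$j=2,3,4$.
\item[(d)] In $\Gamma$, $\phi''\ge0$, and for $\xi\in\R^n$, $s\in\R$,
\begin{align*}
Q_{\phi,b}(\xi,s)&:=4\phi''\xi\cdot\xi+2s\,b\cdot\xi+(\dv b-\Delta^2\phi)s^2\\
&\ge c\,(\phi''\xi\cdot\xi+\mu^3s^2).
\end{align*}
\end{itemize}
More generally, for constant symmetric matrices $A$ near $I$, there are
$\phi_A,b_A,\mu_A$ which have these properties, uniformly in $A$, for the
Euclidean structure defined by $A^{-1}$. The functions $\phi_A,b_A$ are smooth
in $A$, and $\p_Ab_A$ and all $\p_A^\beta\p_x^\alpha\phi_A$ with
$|\alpha|\ge1$ are bounded.
\end{prop}

Let $A,m$ be as in Proposition \ref{cone}, with $\kappa\le1$. Convolving them
with $\pi^{-n/2}e^{-x^2}$ changes $T$ by $O(\kappa)$. By a Neumann series, it
is enough to prove that proposition for the convolved coefficients. We thus
assume that $A$ and $m$ are entire, and that for every $R$,
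\begin{equation}\label{entire}
|\p^\alpha A(x)|+|\p^\alpha m(x)|\le C_{\alpha,R}\,\kappa,
\qquad|\alpha|\ge1,\quad|\Im x|\le R.
\end{equation}

Let $0<\theta\le1\le\rho$. For constant $A$, put
\begin{gather*}
X_A(x)=\theta\rho\,A(\nabla\phi_A)(x/\rho),\qquad
H_A(x)=DX_A(x)=\theta A\phi_A''(x/\rho),\\
j_A=\det(I+iH_A)^{1/2},\qquad
V_A=-j_A^{-1}\dv\big((I+iH_A)^{-2}A\nabla j_A\big).
\end{gather*}
For variable $A$, let $X(x)=X_{A(x)}(x)$, and define $H,j,V$ in the same way.
The matrix $HA$ is symmetric, $|H|\le C\theta$, and the derivatives of $H$
are $O(\rho^{-1}+\kappa)$. Set
\[
\widetilde P=\dv\,(I+iH)^{-2}A\nabla+V,\qquad
\widetilde T=T[\widetilde P],\qquad \D u=HA\nabla u .
\]

\begin{prop}\label{dist}
Fix $\delta_0$ and $\theta$ small enough, and then $\rho$ large enough. There
is $C$ such that if $|z|=1$ and $\Im z\ge C\kappa$, then $\widetilde T$ is
invertible and $\|\widetilde T^{-1}\|\le C/\Im z$.
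\end{prop}

In the rest of this section, $u\in H^2_0(\Gamma)$,
$\widetilde Tu=S\in L^2(\Gamma)$, and $d(x)=\dist(x,\p\Gamma)$. Constants are
independent of $\rho$, $\kappa$ and $z$.

\subsection{The interior estimate}
We claim that for small $\theta$,
\begin{equation}\label{pos}
\Im\langle\widetilde Pf,\bar f\rangle\ge c\|\D f\|^2-C\kappa\|f\|^2,
\qquad f\in H^2_0(\Gamma).
\end{equation}
It suffices to take $f\in C_0^\infty(\Gamma)$. Integrate by parts once, and
add
\[
0=\frac\theta{2\rho}\int\dv\big(b_{A(x)}(x/\rho)|f|^2\big)\,dx .
\]
We estimate the resulting integrand at a point $x$, in linear coordinates in
which $A(x)=I$. The functions $\phi,b,\mu$ are evaluated at $x/\rho$. We have
\[
-\Im(I+iH)^{-2}=2H(I+H^2)^{-2}\ge(2-C\theta^2)H .
\]
Since $\log j_A=\frac12\operatorname{tr}\log(I+iH_A)$, property (c) gives
\[
V=-\frac{i\theta}{2\rho^2}\Delta^2\phi+O(\theta^2\rho^{-2}\mu^3).
\]
With $Q_{\phi,b}$ extended as a Hermitian form, the integrand is therefore at
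least
\[
\frac\theta2\,Q_{\phi,b}(\nabla f,f/\rho)
-C\theta^2\big(\phi''\nabla f\cdot\nabla\bar f+\mu^3|f/\rho|^2\big)
-C\kappa|f|^2 .
\]
The last term accounts for the derivative which falls on $A(x)$ in
$b_{A(x)}$. Now \eqref{pos} follows from (d). From here on $\theta$ is fixed.

Put $v_1=m^{-1}(\widetilde P+z(1+m))u$ and $v_2=m^{-1}(\widetilde P+z)u$. By
\eqref{form} and its symmetry,
\[
(\widetilde P+z)v_1=S,\quad(\widetilde P+z(1+m))v_2=S\quad\text{in }\Gamma,
\qquad v_1-v_2=zu .
\]
Let $\psi$ be smooth with bounded derivatives, equal to $0$ for $d<1$ and to
$1$ for $d>2$. By interior elliptic regularity, $\psi v_l\in H^2_0(\Gamma)$
and $\|v_l\|_{H^1(1<d<2)}\le C(\|v_l\|_{d<3}+\|S\|)$. If $\Im z\ge C\kappa$,
then \eqref{pos} yields
\[
\|\D(\psi v_l)\|^2+\Im z\,\|\psi v_l\|^2
\le C\big(\|S\|\,\|v_l\|+\|v_l\|^2_{d<3}+\|S\|^2\big),\quad l=1,2.
\]
Using $zu=v_1-v_2$ and \eqref{loc}, we conclude that
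\begin{equation}\label{int}
\|\D u\|^2+\Im z\,\|u\|^2
\le C_1\big(\|u\|^2_{d<4}+\|S\|\,\|u\|+\|S\|^2\big).
\end{equation}

\subsection{The boundary estimate}
Let $K$ be one of the cones $\Gamma_p$, $p\in\p\Gamma$, let $Y=Y_p$, and put
$Z_R=\{x:\dist(x,Y)<R\}$.

\begin{prop}\label{bdry}
Given $R_0,\eta>0$, there are $L_0,C$ such that the following holds when
$L\ge L_0$ and $\rho,\kappa^{-1}\ge L^2$. If $p\in\p\Gamma$, $\Gamma_p=K$, and
$\Gamma$ agrees with $K$ in $B(p,3L)$, then
\[
\|u\|_{Z_{R_0}\cap B(p,L)}\le\eta\|\D u\|_{B(p,3L)}+C\|S\|_{B(p,3L)}.
\]
\end{prop}

\begin{proof}
Let $T_p$ be obtained from $\widetilde T$ by freezing $A,m,H$ at $p$ and
omitting $V$. The assumption on $\rho$ and $\kappa$ is used only through the
following fact.
\begin{equation}\label{close}
\begin{gathered}
\text{In $B(p,3L)$, the coefficients of the forms of $\widetilde T$ and $T_p$}\\
\text{differ by $O(1/L)$, and $HA-(HA)(p)=O(1/L)$ in $C^1$.}
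\end{gathered}
\end{equation}
Orthogonality refers to $A(p)^{-1}$ in this proof. By (b), $H(p)$ equals a
scalar $\sigma\in[c\theta,C\theta]$ on $Y^\perp$, and it restricts to a
selfadjoint map $H_Y\ge0$ on $Y$. Write
$N=\|\D u\|_{B(p,3L)}+\|S\|_{B(p,3L)}$.

We first show that for each $R$, and for $L$ large depending on $R$,
\begin{equation}\label{poin}
\|u\|_{H^2(Z_R\cap B(p,2L))}\le C_RN .
\end{equation}
Fix a vector outside $\overline K$, and let $e$ be its projection to
$Y^\perp$. The field $W=He$ satisfies $|W\cdot\nabla u|\le C|\D u|$, and
$W=\sigma e+O(1/L)$ in $C^1$. In time $C(R+1)$ its flow carries
$Z_{R+1}\cap B(p,2L+1)$ out of $\overline K$, staying in $B(p,3L)$, with
Jacobian close to $1$. Since $u=0$ at the endpoints, integration along the
flow gives $\|u\|_{Z_{R+1}\cap B(p,2L+1)}\le C_RN$. Now \eqref{poin} follows
from \eqref{loc}.

Next we study $T_p$. We use coordinates $(y,x')$, where $y$ is the orthogonal
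projection to $Y$, and $x'$ is a fixed linear coordinate on $\R^n/Y$ with
$Z_R=\{|x'|<R\}$. Then $K=Y\times K'$. The Fourier transform in $y$ turns
$T_p$ into
\[
T_p(\zeta)=m(p)^{-1}(1+i\sigma)^{-4}(\Delta'+a_1)(\Delta'+a_2).
\]
Here $\Delta'$ is the Laplacian in $x'$ of a constant metric close to the
standard one, and
\[
a_1=(1+i\sigma)^2\big(z-q(\zeta)\big),\qquad
a_2=(1+i\sigma)^2\big(z(1+m(p))-q(\zeta)\big),
\]
with $q(\zeta)=(I+iH_Y)^{-2}\zeta\cdot\zeta$ in orthonormal coordinates on
$Y$. Since $\Im q\le0$, both $a_l$ lie in the half-plane
$(1+i\sigma)^2\{\Im\ge0\}$, which does not meet $(0,\infty)$. Moreover,
$|a_1-a_2|\ge c$.

We claim that for all $\Lambda,\eta'>0$ there is $R\ge R_0$ such that
\begin{equation}\label{frozen}
\|f\|_{|x'|<R_0}\le\eta'\|\nabla f\|_{|x'|<R}
+R\,\|T_p(\zeta)f\|_{H^{-2}(K'\cap\{|x'|<R\})}
\end{equation}
for all $f\in H_0^2(K')$, all $|\zeta|\le\Lambda$, and all possible values of
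$z,A(p),m(p),H(p)$. Otherwise there are counterexamples $f_j$ for $R=j$, with
$\|f_j\|_{|x'|<R_0}=1$. By \eqref{hardy} and \eqref{loc}, they are bounded in
$H^2_{\rm loc}$. Along a subsequence, the metrics and the numbers
$\sigma,a_1,a_2$ converge, and $f_j\to f$ weakly in $H^2_{\rm loc}$ and
strongly in $L^2_{\rm loc}$. Then $f\ne0$ is locally in $H^2_0(K')$, solves
the limiting homogeneous equation, and satisfies $\|\nabla f\|\le1/\eta'$.
After a linear change of variables, this contradicts Proposition \ref{liou}.

Finally, let $U=\chi((x-p)/L)u\in H^2_0(K)$, where
$\chi\in C_0^\infty(B(0,2))$ equals $1$ on $B(0,1)$. By \eqref{frozen} and
Plancherel's theorem,
\begin{align*}
\|U\|_{Z_{R_0}}\le{}&C\Lambda^{-2}\|U\|_{H^2(Z_{R_0})}
+C\eta'\|\nabla_{x'}U\|_{Z_R}\\
&+C_{R,\Lambda}\|T_pU\|_{H^{-2}(K\cap Z_R)} .
\end{align*}
We have $|\nabla_{x'}U|\le C|(HA)(p)\nabla U|$. By \eqref{close} and
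\eqref{poin}, the right hand side is therefore at most
\[
\big(C_{R_0}\Lambda^{-2}+C\eta'+C_{R,\Lambda}L^{-1}\big)N
+C_{R,\Lambda}\|S\|_{B(p,3L)} .
\]
We choose $\Lambda$ large and $\eta'$ small, which fixes $R$, and then $L_0$
large.
\end{proof}

\subsection{The global estimate}
Choose finitely many hyperplanes through $0$ such that $\overline\Gamma$ is a
union of closed chambers of their arrangement. Let $\Sigma_\ell$ be the set of
points of $\p\Gamma$ which lie on at least $\ell$ of them. We claim that for
all $\ell$ and all $R_0,\eta>0$,
\begin{equation}\label{layer}
\|u\|_{\dist(x,\Sigma_\ell)<R_0}\le\eta\|\D u\|+C\|S\|,
\end{equation}
provided that $\rho$ and $\kappa^{-1}$ are large enough. We use downward
induction on $\ell$, the set $\Sigma_\ell$ being empty for large $\ell$.

Let $L\ge2R_0$ be large. Call $p\in\Sigma_\ell$ regular if each of the
hyperplanes which meet $B(p,3L)$ contains $p$. Then $\Gamma=\Gamma_p$ in this
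ball. For each $K$, take a maximal $L/2$-separated set of regular points with
$\Gamma_p=K$, and sum the squares of the estimates of Proposition \ref{bdry}.
The overlap of the balls $B(p,3L)$ is bounded independently of $L$. This
proves the required bound on the $R_0$-neighborhood of the regular points.

If $p$ is not regular, let $E$ be the intersection of the hyperplanes through
$p$, and let $E'$ be another one which meets $B(p,3L)$. Then
$\dist(p,E\cap E')\le CL$. Move from $p$ towards the nearest point of
$E\cap E'$ until a new hyperplane is first met. This segment lies in
$\p\Gamma$, so $\dist(p,\Sigma_{\ell+1})\le CL$. The induction hypothesis,
with $R_0+CL$ in place of $R_0$, completes the proof of \eqref{layer}.

Since $\Sigma_1=\p\Gamma$, we may insert \eqref{layer} into \eqref{int}, with
$R_0=4$ and $2C_1\eta^2=1$. We obtain
$\Im z\,\|u\|^2\le C(\|S\|\,\|u\|+\|S\|^2)$, and hence
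$\|u\|\le C\|S\|/\Im z$. Proposition \ref{dist} follows from \eqref{up} and
the symmetry of $\widetilde T$.

\section{Removing the distortion}\label{s6}

We now prove Proposition \ref{cone} for polyhedral cones. The parameter $\rho$
is fixed, and $\kappa\le1/C_0$ is as small as we please. For $t\in\C$,
$|t|<2$, let $\Phi_t(x)=x+tX(x)$, $J_t=D\Phi_t$ and $m_t=m\circ\Phi_t$, and put
\begin{gather*}
P_t=(\det J_t)^{-1}\dv\,(\det J_t)\,J_t^{-1}(A\circ\Phi_t)(J_t^{-1})^{\top}\nabla,\\
\langle T_tu,\varphi\rangle
=\int_\Gamma m_t^{-1}(P_t+z(1+m_t))u\;(P_t+z)\varphi\,\det J_t\,dx .
\end{gather*}
This family is holomorphic in $t$, and $T_0=T$. By \eqref{entire} and
Proposition \ref{weight}, the functions $A\circ\Phi_t-A$, $m_t-m$ and $DX-H$
are $O_\rho(\kappa)$, together with their derivatives. We also have
\[
j^{-1}\dv\big(j^2M\nabla(f/j)\big)=\dv(M\nabla f)-j^{-1}\dv(M\nabla j)f
\]
for any symmetric matrix function $M$. It follows that
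\begin{equation}\label{conj}
T_i=j\,\widetilde T\,j+O_\rho(\kappa).
\end{equation}

For small real $t$, the diffeomorphism $\Phi_t$ of $\R^n$ preserves $\Gamma$.
To see this, note that $\Phi_t^{-1}$ is the flow of the time-dependent field
$-J_t^{-1}X$. Let $p\in\p\Gamma$. The points $q\in Y_p$ near $p$ lie in
$\p\Gamma$ and have $Y_q=Y_p$. By (b), $X(q)\in Y_p$ at these points, and
hence $DX(q)Y_p\subset Y_p$. So the field is tangent to $Y_p$ near $p$, and a
trajectory which meets $\p\Gamma$ stays in it.

Let $\Pi$ be the Fourier projection of $L^2(\R^n)$ onto the frequencies
$|\xi|\le\Lambda$. By \eqref{loc}, we can fix $\Lambda$ so large that
\begin{equation}\label{low}
\|u\|\le2\|\Pi u\|+\|Tu\|\qquad\text{if }u\in H_0^2(\Gamma),\ Tu\in L^2(\Gamma).
\end{equation}
For $f\in L^2(\R^n)$ the function $\Pi f$ is entire, and we set
$f_t=((\Pi f)\circ\Phi_t)\det J_t$. Since $|X|\le C\rho$ and
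$\|\p^\alpha\Pi f\|\le\Lambda^{|\alpha|}\|f\|$, Taylor's series shows that
$f_t$ is holomorphic in $t$ with values in $L^2$, and that
\begin{equation}\label{band}
\|f_t\|\le Ce^{C\Lambda\rho}\|f\| .
\end{equation}

Write $z=e^{i\alpha}$, and suppose first that $5\pi/6\le\alpha\le\pi$. Then
$(\Delta+z)(\Delta+z(1+m_0))$ is uniformly coercive, and $m_0T_t$ differs from
it by $O(\delta_0+\theta)+O_\rho(\kappa)$. Thus, if $\delta_0$ and $\theta$
were chosen small enough, $T_t^{-1}$ exists and is bounded for all $|t|<2$.
For small real $t$, a change of variables shows that
$\langle g_t,T_t^{-1}f_t\rangle$ is independent of $t$. By holomorphy,
\begin{equation}\label{ident}
\langle\Pi g,T^{-1}\Pi f\rangle=\langle g_i,T_i^{-1}f_i\rangle,
\qquad f,g\in L^2(\R^n).
\end{equation}

Now fix $\alpha_0\in(0,\pi]$ with
$\eps=\dist(e^{i\alpha_0},[0,\infty))\ge C_0\kappa$. If $C_0$ is large, the
preceding paragraph, Proposition \ref{dist} and \eqref{conj} give
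$\|T_i^{-1}\|\le C/\eps$ for all $\alpha\in[\alpha_0,\pi]$. Let
$\mathcal I\subset[\alpha_0,\pi]$ be the largest interval containing $\pi$ on
which $T$ is invertible. It is relatively open, and \eqref{ident} holds on it
by analyticity in $\alpha$.

Regard $T^{-1}$ as a symmetric operator on $L^2(\R^n)$. On $\mathcal I$,
\eqref{band} and \eqref{ident} show that $\Pi T^{-1}\Pi$ has $L^2$ operator
norm at most $C/\eps$. By \eqref{low}, the same holds for $T^{-1}\Pi$, hence
for its transpose $\Pi T^{-1}$, and by \eqref{low} again for $T^{-1}$. By
\eqref{up},
\[
\|T^{-1}\|_{H^{-2}\to H^2}\le C/\eps,\qquad\alpha\in\mathcal I .
\]
This bound is uniform, so $\mathcal I$ is also closed. Thus
$\mathcal I=[\alpha_0,\pi]$, and the proof is complete.

\section{Conical points}\label{s7}

It remains to prove Proposition \ref{cone} for a smooth cone $\Gamma$. Put
$\Gamma_0=\Gamma$ and $Y_0=\{0\}$. For $0\ne p\in\p\Gamma$, let $\Gamma_p$ be
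the tangent half-space and $Y_p$ the tangent hyperplane. In orthonormal
coordinates $(y,x_n)$ with $\Gamma_p=\{x_n>0\}$, we have
$\Gamma=\{x_n>f(y)\}$ in a conic neighborhood of $p$. Here $f$ is homogeneous
of degree $1$ and $\nabla f(p)=0$. Let $\Theta_p(y,x_n)=(y,x_n-f(y))$. The
following changes are needed.

In Section \ref{s4}, only the proof of \eqref{fred} is affected. Given
$0\neq e\in\p\Gamma$, cut off $f$ to a thin conic neighborhood of $e$, far
from $0$. Then $\Theta_e$ becomes a diffeomorphism of $\R^n$ whose Jacobian
matrix is as close to $I$ in $C^1$ as we please. It transforms $T_a$ into a
small perturbation of $T_a$, which is invertible on the half-space
$\Gamma_e$. The same partition of unity argument gives \eqref{fred}. Hence
Propositions \ref{model} and \ref{liou} hold for $\Gamma$.

Proposition \ref{weight} also holds for $\Gamma$, with
$\nabla\phi(p)\in\R p$ for $p\in\p\Gamma$, as is shown in the appendix. The
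proof of \eqref{int} is unchanged, and so is that of Proposition \ref{bdry}
at $p=0$.

If $p\in\p\Gamma$ and $|p|\ge L^3$, then $\Theta_p$ differs from the identity
by $O(1/L)$ in $C^2(B(p,4L))$. After this change of variables $\Gamma$ agrees
with $\Gamma_p$ in $B(p,3L)$, and \eqref{close} still holds. The proof of
Proposition \ref{bdry} for a half-space thus gives, for large $L$ and
$\rho,\kappa^{-1}\ge L^2$,
\[
\|u\|_{\{d<4\}\cap B(p,L/2)}\le\eta\|\D u\|_{B(p,4L)}+C\|S\|_{B(p,4L)} .
\]
We sum the squares over a maximal $L/4$-separated set of such points. We then
apply Proposition \ref{bdry} at $0$ with $R_0=L^3+4$. This gives
$\|u\|_{d<4}\le C\eta\|\D u\|+C_\eta\|S\|$, and Proposition \ref{dist} follows
as before.

Finally, in the proof in Section \ref{s6} that $\Phi_t$ preserves $\Gamma$,
we replace $Y_p$ by $\R p$. This completes the proof of Proposition
\ref{cone}, and of Theorem \ref{main}.

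\appendix
\section{Construction of the convex function}

We prove Proposition \ref{weight}, first for a polyhedral cone and $A=I$. All
functions will be invariant under translations by $Y_0$. We use induction on
the codimension $k$ of $Y_0$. Passing to the quotient, we assume that
$\Gamma\subset\R^k$ and $Y_0=\{0\}$.

\subsection{The half-line}
If $k=1$, we may take $\Gamma=(0,\infty)$. Let $F(t)=t+(1+t)^{-1}$ for
$t\ge0$, extended smoothly to $\R$ so as to be constant for $t\le-1/2$. Put
\[
\phi=F,\qquad b=-16(1+t)^{-4},\qquad\mu=(1+t)^{-5/3}.
\]
Then $F'(0)=0$, $F''(0)=2$, and (a)--(c) hold. Also
\[
Q_{\phi,b}=8(1+t)^{-3}\xi^2-32(1+t)^{-4}s\xi+40(1+t)^{-5}s^2,
\]
which gives (d), since $16^2<8\cdot40$.

\subsection{The vertex}
Let $k\ge2$, $\phi_0=\jx$, $\mu_0=\jx^{-1}$ and $r=|x|$. Splitting vectors
into radial and angular parts, we have
\begin{gather*}
\phi_0''\xi\cdot\xi=\mu_0^3\xi_r^2+\mu_0|\xi_\perp|^2,\\
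-\Delta^2\phi_0=(k-1)(k-3)\mu_0^3+6(k-3)\mu_0^5+15\mu_0^7 .
\end{gather*}
We look for $b_0=O(\mu_0^2)$ such that $(\phi_0,b_0,\mu_0)$ satisfies (d). Put
$G=\frac14(\mu_0^{-3}b_{0,r}^2+\mu_0^{-1}|b_{0,\perp}|^2)$. By completing the
square, it suffices to have $G\le C\mu_0^3$ and
\begin{equation}\label{sq}
\dv b_0-\Delta^2\phi_0-G\ge c\mu_0^3\quad\text{in }\Gamma .
\end{equation}
For $k\ge4$ take $b_0=0$. For $k=2,3$, choose a polar axis such that the polar
angle satisfies $|\vartheta|\le\vartheta_0<\pi$ in $\Gamma$.

If $k=3$, let $b_0=\gamma r\mu_0^3\tan(\vartheta/2)e_\vartheta$. Then
$\dv b_0=\gamma\mu_0^3$ and $G\le C\gamma^2\mu_0^3$, so \eqref{sq} holds for
small $\gamma>0$.

If $k=2$, take $1/2<\gamma<\pi/(2\vartheta_0)$ and
\[
b_0=-3r\mu_0^5e_r+4\gamma r\mu_0^3\tan(\gamma\vartheta)e_\vartheta .
\]
Then
\begin{gather*}
\dv b_0=9\mu_0^5-15\mu_0^7+4\gamma^2\mu_0^3(1+\tan^2\gamma\vartheta),\\
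G\le\tfrac94\mu_0^5+4\gamma^2\mu_0^3\tan^2\gamma\vartheta ,
\end{gather*}
and \eqref{sq} holds with $c=4\gamma^2-1$.

\subsection{The induction step}
For a unit vector $e\in\p\Gamma$ we have $e\in Y_e$, so the induction
hypothesis provides $\phi_e,b_e,\mu_e$ for $\Gamma_e$. Let
$\chi_e=g_e(x\cdot e/\jx)$, where $g_e\in C_0^\infty(\R,[0,1])$ equals $1$
near $1$. We take the support of $g_e$ so small that $0\notin\supp\chi_e$ and
$\Gamma=\Gamma_e$ in a conic neighborhood of $\supp\chi_e$. By compactness,
we can choose finitely many $e$ such that at each sufficiently distant point
of $\p\Gamma$ one of the $\chi_e$ equals $1$. For large $N$, put
\[
\phi=N\phi_0+\sum\chi_e^6\phi_e,\quad b=Nb_0+\sum\chi_e^6b_e,\quad
\mu=\mu_0+\sum\chi_e^2\mu_e .
\]
Write $\psi=\chi_e^6$. We have $|\phi_e|\le C\jx$ and
$\nabla^j\chi_e=O(\mu_0^j)$. Since
$x\cdot\nabla(x\cdot e/\jx)=\mu_0^3\,x\cdot e$, we also have
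$\nabla^j(x\cdot\nabla\psi)=O(\mu_0^{2+j})$. Properties (a) and (c) now follow
from Leibniz' rule.

To prove (d), let $\mathcal E=(\psi\phi_e)''-\psi\phi_e''$. Then
$\mathcal E=O(\mu_0)$, and
\[
\mathcal Ex=(x\cdot\nabla\psi)\nabla\phi_e
+(x\cdot\nabla\phi_e-\phi_e)\nabla\psi+\phi_e\nabla(x\cdot\nabla\psi).
\]
By (a) for $\phi_e$, this gives $\mathcal Ee_r=O(\mu_0^2)$ and
$\mathcal Ee_r\cdot e_r=O(\mu_0^3)$. Consequently,
\begin{equation}\label{e1}
|\mathcal E\xi\cdot\xi|\le C\phi_0''\xi\cdot\xi .
\end{equation}
Next, by (c) for $\phi_e$, we have for every $\eta>0$,
\begin{equation}\label{e2}
\begin{aligned}
|\nabla\psi\cdot b_e|+|\Delta^2(\psi\phi_e)-\psi\Delta^2\phi_e|
&\le C\mu_0(\mu_0+\chi_e^2\mu_e)^2\\
&\le\eta\,\chi_e^6\mu_e^3+C_\eta\mu_0^3 .
\end{aligned}
\end{equation}
Taking $\eta$ small, we obtain
\[
Q_{\phi,b}\ge(cN-C)(\phi_0''\xi\cdot\xi+\mu_0^3s^2)
+c\sum\chi_e^6(\phi_e''\xi\cdot\xi+\mu_e^3s^2).
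\]
By \eqref{e1}, $\phi''$ lies between the two matrices
$(N\pm C)\phi_0''+\sum\chi_e^6\phi_e''$. This proves (d) for large $N$.

To prove (b), let $p\in\p\Gamma$. Consider the functions whose gradient at $p$
lies in $Y_p$ and whose Hessian at $p$ acts as a scalar on $Y_p^\perp$. Any
smooth function of finitely many of them is again of this kind. The function
$\jx$ is of this kind, since $p\in Y_p$. If $p\in\supp\chi_e$, so are
$x\cdot e$ and $\phi_e$, because $\Gamma_p=(\Gamma_e)_p$ and
$e\in Y_e\subset Y_p$. Hence so is $\phi$. The lower bound for $\phi''$ gives
\[
\tau(p)\ge(N-C)\langle p\rangle^{-1}+c\sum\chi_e^6(p)\ge c>0 .
\]

\subsection{Smooth cones}
Let $t$ be the signed distance to $\p\Gamma$, positive in $\Gamma$. It is
smooth and homogeneous of degree $1$ in a conic neighborhood of
$\p\Gamma\setminus\{0\}$. We repeat the construction with the $\chi_e$
supported in that neighborhood, and with
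\[
\phi_e=F(t)-1,\qquad b_e=-16(1+t)^{-4}\nabla t,\qquad\mu_e=(1+t)^{-5/3}.
\]
On $\supp\chi_e$ we have $|\nabla t|=1$, $t''x=0$ and
$\nabla^jt=O(\mu_0^{j-1})$, and $\phi_e$ satisfies (a) there. In
$\Gamma\cap\supp\chi_e$ it follows that
$|\nabla^j\phi_e|\le C(\mu_0+\mu_e)^{j-1}$ for $j=2,3,4$, and that
\begin{gather*}
\phi_e''\xi\cdot\xi=F''(t)(\nabla t\cdot\xi)^2+O(\phi_0''\xi\cdot\xi),\\
\dv b_e-\Delta^2\phi_e=40(1+t)^{-5}+O\big(\mu_0(\mu_0+\mu_e)^2\big).
\end{gather*}
The main terms are those of the half-line. After multiplication by
$\chi_e^6$, the errors obey the bounds in \eqref{e1} and \eqref{e2}. Thus (a),
(c) and (d) follow as before. On $\p\Gamma$ we have $\phi_e=0$,
$\nabla\phi_e=0$ and $\phi_e''=2\nabla t\otimes\nabla t$. This gives (b), with
$\nabla\phi(p)=Np/\langle p\rangle$.

\subsection{Dependence on the metric}
For $A$ near $I$, we make the same construction with the metric $A^{-1}$ and
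the metrics it induces on the quotients. We keep the rays $\R_+e$, the polar
axes, the functions $g_e$ and the constants $\gamma,N$. The finitely many
conditions on supports, coverings and angles can be imposed with a margin.
They then persist for $A$ near $I$, and all the estimates are uniform.

On their respective quotients, $\jx$ and $\chi_e$ are symbols of orders $1$
and $0$ which depend smoothly on $A$. The fields $b_0$ and
$(1+t)^{-4}\nabla t$ have bounded derivatives in $A$. The distance $t$ to a
flat or curved face satisfies $\p_A^\beta t=O(|t|)$, and
$(1+|t|)^{j-1}F^{(j)}(t)$ is bounded for $j\ge1$. The bounds on
$\p_A^\beta\p_x^\alpha\phi_A$ and $\p_Ab_A$ follow by induction, using
Leibniz' rule. This completes the proof of Proposition \ref{weight}.

\end{document}
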